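# Maps that take lines to circles, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a continuous map from a convex open subset of $\mathbb R^m$ to $S^n$ that takes lines to circles has its image in one circle, or is a classical central projection, or is a quadratic rational map. The dimensions are arbitrary, and no differentiability, injectivity or rank condition is assumed. We also determine all dimensions in which Khovanskii's rigidity theorems hold: they fail in dimension $n$ exactly when $n=N+r$ with $2\le r\le\rho(N)$, where $\rho$ is the Hurwitz–Radon function. Finally, we strengthen Timorin's theorem on local projections and Clifford algebras.

## 1. Introduction

In [T2], Timorin asks for a description of all smooth or continuous maps from an open subset of $\mathbb R^m$ to $S^n$ that take lines to circles. His main theorem concerns *vector lines*, that is, lines through $0$. Let a smooth germ $(\mathbb R^{r+n},0)\to(\mathbb R^n,0)$ be the identity on $\mathbb R^n$ and take vector lines to circles. Assume that the images of vector lines outside $\mathbb R^n$ do not degenerate to lines. Then the circles are those given by the Hopf map of a Clifford module.

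The strongest related results known to me are the following.

* For $n=2$ (Khovanskii [Kh]) and $n=3$ (Izadi [Iz]), smooth diffeomorphisms taking lines to circles are central projections. In these dimensions, if a smooth germ of diffeomorphism takes vector lines to circles, then the circles have a second common point.
* Both statements fail for $n=4$ [T1]. There, an analytic diffeomorphism taking lines to circles is a central projection or a restriction of a quaternionic Hopf fibration [T4].
* In all dimensions, an analytic germ of rank at least $2$ that takes vector lines to circles takes them to the same circles as some quadratic map does [T3]. This describes the circles through one point, but not the map.
* For two-dimensional sources, smooth maps to $\mathbb{RP}^3$ taking lines to plane curves are classified in [PT]. Algebraic surfaces in $S^n$ containing a circle through any two points are classified in [Ko].

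### Conventions

Throughout, $n\ge2$. Equip $E=\mathbb R\oplus\mathbb R^n\oplus\mathbb R$ with the Lorentz form $\langle X,X\rangle=|y|^2-st$, where $X=(s,y,t)$. The sphere $S^n$ is the set of null lines in $E$. We identify it with $\mathbb R^n\cup\{\infty\}$ by $y\mapsto[(1,y,|y|^2)]$ and $\infty\mapsto[(0,0,1)]$. A *chart* is this identification composed with a Möbius transformation.

Circles include straight lines completed by $\infty$. A set lies in a circle if and only if its lifts to $E$ span a space of dimension at most $3$. A map *takes lines to circles* if it sends each segment in its domain into a circle.

A map is *quadratic* if it equals $[Q]$, where $Q:\mathbb R^m\to E$ is a polynomial of degree at most $2$, $\langle Q,Q\rangle\equiv0$, and $Q$ has no zero in the domain. It is *projective* if it equals $M/\ell$ in some chart, where $M:\mathbb R^m\to\mathbb R^n$ and $\ell:\mathbb R^m\to\mathbb R$ are affine and have no common zero in the domain. Projective maps are quadratic, with $Q=(\ell^2,\ell M,|M|^2)$.

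### New results

**Theorem 1.** *Let $U\subset\mathbb R^m$ be open and convex. Let $f:U\to S^n$ be continuous, with image not contained in a circle. Then $f$ takes lines to circles if and only if it has one of the following forms.*

* **(Q)** *$f$ is quadratic.*
* **(R)** *$f=\big[L+\sqrt{-\varepsilon\langle L,L\rangle}\;v\big]$, where $\langle v,v\rangle=\varepsilon=\pm1$, the map $L:\mathbb R^m\to v^\perp$ is affine, and the radicand is positive on $U$.*
* **(T)** *In some chart, $f=M/\ell$ where $\ell>0$ and $f=\infty$ where $\ell\le0$. Here $M,\ell$ are affine and have no common zero in $U$.*

*In particular, such a map is real analytic unless it is constant on a nonempty open set.*

Call a map *classical* if it is projective or of type (R) or (T). These maps are central projections onto the sphere, with centre $[v]$ or $\infty$. Quadratic maps correspond to quadratic maps between Euclidean spheres [T3, §5]. Listing all of those would include solving Hurwitz's problem on sums of squares, which I do not attempt.

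For $N=2^{4i+j}\cdot(\text{odd})$ with $0\le j\le3$, put $\rho(N)=8i+2^j$. Call $n$ *rigid* if it cannot be written as $N+r$ with $N\ge1$ and $2\le r\le\rho(N)$.

**Theorem 2.** *The following are equivalent.*

1. *$n$ is rigid.*
2. *Every continuous map from a convex open subset of $\mathbb R^n$ to $S^n$ that takes lines to circles, and whose image has an interior point, is classical.*
3. *If a $C^4$ germ $(\mathbb R^n,0)\to(\mathbb R^n,0)$ of rank $n$ takes germs of vector lines to circles, then these circles have a second common point in $S^n$.*

*If $n\ge3$ is rigid, then 2 and 3 hold for every source $\mathbb R^m$, with lines in the kernel of the differential omitted in 3.*

The rigid dimensions below $273$ are $2,3,5,9$ and all $n\equiv1\pmod{16}$, while $273$ is not rigid. Every $n=2^j+1$ is rigid.

The third theorem strengthens the main theorems of [T2] and [T3] directly. For a Euclidean space $V$, let $\mathrm{Cliff}(V)$ be the Clifford algebra with relations $v^2=-|v|^2$.

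**Theorem 3.** *Let $\Phi:(\mathbb R^m,0)\to(\mathbb R^n,0)$ be a germ.*

*(a) Suppose that $\Phi$ is $C^4$, takes germs of vector lines to circles, and has $d_0\Phi\ne0$. Then some quadratic map with the same 1-jet takes every vector line outside $K=\ker d_0\Phi$ to the same circle as $\Phi$ does. This is false for $C^3$ germs.*

*(b) If, in addition, $\Phi$ is the identity on $\mathbb R^n\subset\mathbb R^m$, this map can be taken to be*
$$K\oplus\mathbb R^n\ni(\alpha,x)\longmapsto\phi(1-\iota\alpha)^{-1}x,\tag{1}$$
*where $\phi$ is a representation of some $\mathrm{Cliff}(V)$ in $\mathbb R^n$, with $V$ acting by skew operators, and $\iota:K\to\mathbb R\oplus V$ is linear.*

*(c) Suppose only that $\Phi$ is continuous, is the identity on $\mathbb R^n$, and takes all lines near $0$ to circles. Then $\Phi$ equals a map (1) near $0$.*

## 2. Jets and quadratic maps

This section adapts arguments of [T1, T3]. Write Taylor expansions as $A+B+C+D+\cdots$, with terms homogeneous of degrees $1,2,3,4$ in $x$, and put $a=|A|^2$.

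If $\operatorname{rank}A\ge2$, then $a$ is prime in $\mathbb R[x]$. In that case a polynomial map $P$ with $P\wedge A=0$ is a polynomial multiple of $A$, because $A$ has two coprime components.

**Lemma 2.1.** *Let a $C^4$ germ $\Phi=A+B+C+D+o(|x|^4)$ take germs of vector lines to circles. Then*
$$a\,C\wedge A=2(A,B)\,B\wedge A,\qquad a\,D\wedge A=\big(|B|^2+2(A,C)\big)\,B\wedge A.\tag{2}$$
*If $\operatorname{rank}A\ge2$, there are a linear form $p$ and quadratic forms $q,\sigma$ with*
$$(A,B)=pa,\qquad |B|^2=qa,\qquad C-2pB+qA=\sigma A.\tag{3}$$

*Proof.* The germ $t\mapsto(\Phi(tx),|\Phi(tx)|^2)$ lies in a two-dimensional vector space. So do its Taylor coefficients
$$(A,0),\quad(B,a),\quad\big(C,2(A,B)\big),\quad\big(D,|B|^2+2(A,C)\big).$$
The first two are independent when $A(x)\neq0$. This gives (2).

Now let $\operatorname{rank}A\ge2$. Contracting the first identity with $A$ gives $a\mid(A,B)^2A$, so $(A,B)=pa$. Hence $(C-2pB)\wedge A=0$. Thus $C-2pB$ is a polynomial multiple of $A$, and $a\mid(A,C)$. Contracting the second identity with $B$ now gives $a\mid|B|^4A$, so $a\mid|B|^2$. ∎

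The proof also shows that, when $A(x)\ne0$, the circle depends only on $A(x)$ and on $B(x)$ modulo $A(x)$.

Whenever $(A,B)=pa$ and $|B|^2=qa$, define the *model*
$$g=\frac{A+B-2pA}{1-2p+q}.\tag{4}$$
Its 2-jet is $A+B$. It is quadratic because $|A+B-2pA|^2=(1-2p+q)a$.

Every quadratic map takes lines to circles, since the values of $Q$ on a line span at most three dimensions.

**Lemma 2.2.** *Let $g$ be quadratic, with $g(0)=0$ and rank at least $2$ at $0$. Then $g$ equals the model of its 2-jet, and $\sigma=0$. If the circles of a nonempty open set of vector lines have a second common point, then $g$ is projective.*

*Proof.* Write $Q=(1+p'+q',\,P,\,Q_\infty)$ with $p'$ linear and $q'$ quadratic. Then $P=A+B+p'A$. Comparing degrees in $|P|^2=(1+p'+q')Q_\infty$ gives successively $Q_\infty=a$, $p'=-2p$ and $q'=q$. This is (4). The cubic part of $(1-2p+q)g$ vanishes, so $\sigma=0$.

For the last claim, choose the chart so that the second point is $\infty$. Then $B\wedge A=0$, so $B=pA$ and $q=p^2$. Hence $g=A/(1-p)$. ∎

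**Lemma 2.3.** *Let $Q$ be a polynomial map of degree at most $2$ with $\langle Q,Q\rangle\equiv0$ and $[Q]$ nonconstant. If $Q(z)=0$, then $Q(z+x)$ is homogeneous of degree $2$ in $x$.*

*Proof.* Write $Q(z+x)=Q_1(x)+Q_2(x)$ by degrees. All the products $\langle Q_i,Q_j\rangle$ vanish. Totally isotropic subspaces of $E$ have dimension at most one. So if $Q_1\ne0$, its image is a null line, which also contains the image of $Q_2$. Then $[Q]$ is constant. ∎

## 3. Smooth maps

**Proposition 3.1.** *Let $f$ be a $C^\infty$ map on a ball that takes lines to circles and has rank at least $2$ somewhere. Then, on some smaller ball, either $f$ is quadratic or the following holds.*

$(*)$ *There are $v\in E\setminus0$ and an affine map $L:\mathbb R^m\to E/\mathbb Rv$ such that, for every $z$, the lifts of $f(z)$ project to nonzero multiples of $L(z)\neq0$.*

The division into the cases $c=0$ and $c\ne0$ below parallels the four-dimensional argument of [T4].

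*Proof.* Shrink the ball so that $f$ is $\mathbb R^n$-valued and has rank at least $2$ everywhere. Expand $f(z+x)-f(z)=A+B+C+D+\cdots$. The polynomials in (3) now depend smoothly on $z$.

Write $d$ for the differential in $x$ and $d_z$ for the differential in $z$, both evaluated on the same constant vector. Then
$$d_zA=dB,\qquad d_zB=dC,\qquad d_zC=dD.$$

**Step 1: $\sigma=c(z)a$.** Fix $z_0$ and let $g$ be the model with the same 2-jet as $f$ at $z_0$. By Lemma 2.2, the form $\sigma$ of $g$ vanishes at all points near $z_0$. Let $\delta$ denote the value of a quantity for $f$ minus its value for $g$, at $z_0$. Then
$$\delta C=\sigma A,\qquad\delta(d_zA)=0,\qquad\delta(d_za)=0,\qquad\delta(d_zB)=d(\sigma A).$$
Differentiate $(A,B)=pa$ in $z$ for both maps and subtract:
$$a\,\delta(d_zp)=(A,d(\sigma A))=a\,d\sigma+\tfrac12\sigma\,da.$$
Thus $a\mid\sigma\,da$. Since $a$ is prime, $\sigma=ca$ with $c\in\mathbb R$. This holds at every $z_0$, so $c$ is a smooth function of $z$.

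The last equation, and the same computation for $|B|^2=qa$, give
$$\delta(d_zp)=\tfrac32c\,da,\qquad\delta(d_zq)=2c\big(p\,da+(B,dA)\big).\tag{5}$$

**Step 2: the case $c\equiv0$.** By (3), the curves $y(t)=f(z_0+tx)$ and $y(t)=g(z_0+tx)$ both satisfy
$$|y'|^2y'''=3(y',y'')y''-\tfrac32|y''|^2y',$$
with the same initial 2-jet. Choose $x_0$ with $A(x_0)\ne0$. Uniqueness for ordinary differential equations shows that the curves agree for $x$ near $x_0$ and small $t$. So $f=g$ on an open set.

From now on we may assume that $c$ vanishes nowhere.

**Step 3: $B=\lambda A+ab$, with $\lambda$ linear in $x$ and $b$ independent of $x$.** Define a linear form $\mu$ by $d_zc=4c\,d\mu$. Put $\lambda=p-\mu$ and $\Delta=\delta D/c$.

Differentiate in $z$ the identity $C-2pB+qA=caA$ for $f$ and the identity $C-2pB+qA=0$ for $g$. Subtracting gives
$$c\,d\Delta-2B\,\delta(d_zp)-2pc\,d(aA)+A\,\delta(d_zq)=c\big(4aA\,d\mu+2(A,dB)A+a\,dB\big).$$
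By (5), this becomes
$$d\Delta=3B\,da+a\,dB+2pa\,dA+A\theta,\qquad\theta=4a\,d\mu+2(A,dB)-2(B,dA).\tag{6}$$
Evaluate (6) on the vector $x$. Euler's identity yields $\Delta=2aB+a(p+\mu)A$. Substituting this into (6), we get
$$a\,dB-B\,da-\lambda a\,dA=A\big(\theta-d(a(\lambda+2\mu))\big).\tag{7}$$

On the connected set $\{a\ne0\}$ write $B=\lambda A+aG$. Then $(A,G)=\mu$, and hence
$$(A,dB)-(B,dA)=a\,d\lambda+\mu\,da-a\,d\mu+2a(A,dG).$$
Equation (7) now reads
$$a^2dG+A(a\,d\lambda-\lambda\,da)=A\big(a\,d\lambda-\lambda\,da+4a(A,dG)\big).$$
So $a\,dG=4(A,dG)A$. Taking the inner product with $A$ gives $(A,dG)=0$, and therefore $dG=0$. Put $b=G$. Both $\lambda$ and $b$ are smooth in $z$.

**Step 4: the centre.** Let $F=(1,f,|f|^2)$, and let $F_1,F_2,F_3$ be its homogeneous Taylor terms at $z$. Put $\mathbf n=(0,b,2(f,b)+1)$. From Step 3 and (3),
$$F_2=\lambda F_1+a\mathbf n,\qquad F_3=2pF_2+(\sigma-q)F_1,\qquad\langle F,\mathbf n\rangle=-\tfrac12,\qquad\langle F,F_1\rangle=0.$$
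Let a dot denote the $z$-derivative in the direction $x$. Then $\dot F_1=2F_2$, $\dot F_2=3F_3$ and $\dot a=4pa$. Differentiating the first identity gives
$$a\dot{\mathbf n}=2\mu a\,\mathbf n+\kappa F_1$$
for some quadratic form $\kappa$. Thus $a\mid\kappa A$, so $\kappa=k(z)a$.

In terms of differential forms in $z$, we have $d_z\mathbf n=\omega\mathbf n+k\,d_zF$, where $\omega=2\mu$. Taking the exterior derivative,
$$0=(d_z\omega)\,\mathbf n+(d_zk-k\omega)\wedge d_zF.$$
Pairing with $F$ gives $d_z\omega=0$. Since $d_zF$ has rank at least $2$, it follows that $d_zk=k\omega$.

The vector $\mathbf n-kF$ is nonzero and satisfies $d_z(\mathbf n-kF)=\omega(\mathbf n-kF)$. It therefore spans a fixed line $\mathbb Rv$, and $\langle F,v\rangle\ne0$.

**Step 5: the projection from $v$.** A bar denotes reduction modulo $v$. We have $\bar F_2=\lambda\bar F_1+ka\bar F$. Since $v\notin F^\perp$, the vector $\bar F$ is nonzero and the map $[\bar F]$ has rank at least $2$.

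Locally, rescale $\bar F$ to a map $\psi$ with values in an affine hyperplane missing $0$. Its Taylor terms satisfy $\psi_2=\eta\psi_1$ for a 1-form $\eta$. In coordinates,
$$\partial_i\partial_j\psi=\eta_i\partial_j\psi+\eta_j\partial_i\psi.$$
Put $T(x,w)=(\partial_w\eta)(x)-\eta(x)\eta(w)$. Symmetry of the third derivatives of $\psi$ gives
$$\big(2T(x,w)-T(w,x)\big)\psi_1(x)=T(x,x)\psi_1(w).$$
For generic $x,w$ the vectors $\psi_1(x),\psi_1(w)$ are independent, so $T=0$.

Hence $\eta$ is closed, say $\eta=-d_zu/u$ with $u>0$. The equation $T=0$ says that $u$ has zero Hessian. Then $L=u\psi$ also has zero Hessian, which proves $(*)$. ∎

## 4. From continuity to smoothness

In Sections 4 and 5, $U$ is open and convex, $f:U\to S^n$ is continuous and takes lines to circles, and $f(U)$ lies in no circle.

A *chord* is a nonempty intersection of a line with $U$. If $f$ is nonconstant on a chord $l$, then $f(l)$ is infinite and lies in a unique circle $\mathcal C(l)$. A circle depends smoothly on three distinct points, so $\mathcal C(l)$ depends continuously on $l$.

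**Lemma 4.1.** *If $f$ is nonconstant on a ball $\Omega\subset U$, then $f(\Omega)$ lies in no circle. If $f$ is also smooth on $\Omega$, it has rank at least $2$ somewhere in $\Omega$.*

*Proof.* Suppose that $f(\Omega)$ lies in a circle $\mathcal C$. The open set $W=U\setminus f^{-1}(\mathcal C)$ is nonempty. If a chord $l$ meets $W$, then $f$ is constant on $l\cap\Omega$, since otherwise $\mathcal C(l)=\mathcal C$. Near any point of $\Omega$, this applies to all lines in $m$ independent directions. So $f$ is locally constant on $\Omega$, a contradiction.

If $f$ is smooth with maximal rank $1$, the rank theorem shows that the image of a small ball about a point of rank $1$ lies in the image of a segment. This contradicts the first part. ∎

Call $z$ *regular* if there are chords $l_1,l_2$ through $z$, with $f$ nonconstant on each, whose circles have different tangent lines at $f(z)$. Regular points form an open set $\mathcal R$.

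Given such $z,l_1,l_2$, there is a smooth map $I$, defined on pairs of circles near $(\mathcal C(l_1),\mathcal C(l_2))$, with
$$f(l\cap l')=I\big(\mathcal C(l),\mathcal C(l')\big)\tag{8}$$
for all intersecting chords $l,l'$ near $l_1,l_2$. To define $I$, work in a chart and project short arcs of the two circles to the plane spanned by the two tangents at $f(z)$. The projected arcs cross once, transversally. Let $I$ be the corresponding point of the first arc.

**Proposition 4.2.** *If $m=2$, then $f$ is $C^\infty$ and nonconstant on some disc.*

*Proof.* **Step 1: we may assume that $f$ is nonconstant on every segment.** Suppose that $f$ has constant values $y\ne y'$ on segments $J,J'$ that do not lie on one line. Choose a chord $l$ crossing both transversally at interior points.

The points where $f$ is locally constant have countable image, whereas $f(l)$ is uncountable. So there is $z\in l$ with $f(z)\notin\{y,y'\}$ at which $f$ is not locally constant.

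Consider the chords $l'$ passing near $z$ in a fixed direction close to, but different from, that of $l$. Their circles share the three points $y,y',f(l\cap l')$ with $\mathcal C(l)$, so they equal $\mathcal C(l)$. These chords cover a neighbourhood of $z$, contradicting Lemma 4.1.

Thus, if $f\equiv y$ on a segment $J$, then $f$ is nonconstant on every segment in any disc that avoids $f^{-1}(y)$ and the line of $J$. By Lemma 4.1 we may replace $U$ by such a disc.

**Step 2: $\mathcal R\ne\emptyset$.** Suppose that there are no regular points. Take any $z$ and a chart with $f(z)=\infty$. The circles of the chords through $z$ are then parallel straight lines. They vary continuously and are not all equal, so three of them are distinct.

Choose a chord $l$ crossing the three corresponding chords at points where $f\ne\infty$. This is possible because $f^{-1}(\infty)$ is nowhere dense in each chord. Then $\mathcal C(l)$ is tangent to three distinct parallel lines at finite points, which is impossible.

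Now fix any $z\in\mathcal R$. Choose affine coordinates in which $z=0$, the chord $l_1$ is horizontal and $l_2$ is vertical.

**Step 3: $l\mapsto\mathcal C(l)$ is injective near $l_1$.** Suppose that $\mathcal C(l)=\mathcal C(\tilde l)$ with $l\ne\tilde l$ near $l_1$. By (8), $f(l\cap l')=f(\tilde l\cap l')$ for all $l'$ near $l_2$. Rotate $l'$ slightly about a point of $\tilde l\setminus l$. This shows that $f$ is constant on a segment of $l$, contradicting Step 1.

**Step 4: monotonicity on transversals.** Call $\zeta\in l_1$ *bad* if $f$ is not injective on any vertical segment centred at $\zeta$. We claim that all bad points have the same image.

On a short vertical segment write $f=\gamma\circ h$, where $\gamma$ is a smooth regular injective parametrization of a circular arc and $h$ is real-valued. If $h$ is not injective, it has an interior local extremum, say at $t_0$. For every small $\tau>0$, the function $h(t+\tau)-h(t)$ then has a zero in $[t_0-\tau,t_0]$. So any neighbourhood of a bad point contains vertical pairs with equal images, at every sufficiently small separation.

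Suppose that $\zeta,\zeta'$ are bad and have different images. Choose $0<\vartheta<1$ such that $(1-\vartheta)\zeta+\vartheta\zeta'$ has a third image. Let $e=(0,1)$. We can find $w,w'$ arbitrarily close to $\zeta,\zeta'$, and an arbitrarily small $\tau>0$, such that
$$f(w)=f(w+\vartheta\tau e),\qquad f(w')=f\big(w'-(1-\vartheta)\tau e\big).$$
Consider the chord through $w,w'$ and the chord through the two shifted points. They are distinct, close to $l_1$, and cross at $(1-\vartheta)w+\vartheta w'$. Their circles therefore share three distinct points. This contradicts Step 3 and proves the claim.

We can therefore choose three points $(c_i,0)\in\mathcal R$, $i=1,2,3$, with $c_i\neq0$, that are not bad and have distinct images. On short vertical segments in $\mathcal R$ through them, $f=\gamma_i\circ h_i$ with $h_i$ continuous and monotone. Symmetrically, choose points $(0,c_i)$ and monotone functions $h_i$ on horizontal segments, for $i=4,5,6$.

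**Step 5: averaging.** This step uses a standard idea from the regularity theory of functional equations; see [Já].

For $\xi$ near $0$ and small $s,t$, the lines through $\xi$ with directions $(1,s)$ and $(t,1)$ meet the six segments at the coordinates
$$u_i=\xi_2+s(c_i-\xi_1)\quad(i\le3),\qquad u_i=\xi_1+t(c_i-\xi_2)\quad(i\ge4).$$
By (8), in a chart we have $f(\xi)=H(h_1(u_1),\dots,h_6(u_6))$ with $H$ smooth. Let $\chi$ be a smooth bump function of integral $1$ with small support near $0$. Then
$$f(\xi)=\iint\chi(s,t)\,H\big(h_1(u_1),\dots,h_6(u_6)\big)\,ds\,dt.$$

Define $f^\epsilon$ by the same integral, with each $h_i$ replaced by a monotone mollification $h_i^\epsilon$. Differentiate in $\xi_j$. In the $i$-th term of the chain rule, use $u=u_i$ as an integration variable in place of $s$ (if $i\le3$) or $t$ (if $i\ge4$). This is allowed because $c_i\ne0$. We obtain
$$\partial_jf^\epsilon(\xi)=\sum_i\int K^\epsilon_{ij}(\xi,u)\,dh_i^\epsilon(u).$$
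For $i\le3$ the kernel is
$$K_{ij}^\epsilon(\xi,u)=\frac1{|c_i-\xi_1|}\int\Big[\chi\cdot(\partial_iH)\big(h_1^\epsilon(u_1),\dots,h_6^\epsilon(u_6)\big)\,\frac{\partial u_i}{\partial\xi_j}\Big]_{s=\frac{u-\xi_2}{c_i-\xi_1}}dt,$$
and the formula for $i\ge4$ is symmetric.

The kernels have a common compact support in $u$. They converge uniformly to the continuous kernels $K_{ij}$ formed with the $h_i$. The measures $dh_i^\epsilon$ have bounded mass and converge weakly to $dh_i$. Also $f^\epsilon\to f$ uniformly. Hence, as distributions,
$$\partial_jf(\xi)=\sum_i\int K_{ij}(\xi,u)\,dh_i(u).$$

Suppose that $f$ is $C^k$ on $\mathcal R$, with $k\ge0$. Then the $h_i$ and $K_{ij}$ are $C^k$, so $f$ is $C^{k+1}$ near $z$. Since $z\in\mathcal R$ was arbitrary, induction shows that $f$ is $C^\infty$ on $\mathcal R$. ∎

## 5. Proof of Theorem 1

In each of the three forms, the lifts of the image of a line span at most three dimensions. This proves sufficiency. We prove necessity by induction on $m$. For $m=1$ there is nothing to prove.

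**Step 1: $f$ is smooth and nonconstant on some ball.** For $m=2$ this is Proposition 4.2. Let $m\ge3$.

Take a chord on which $f$ is nonconstant and a point whose image is off its circle. They span a plane $\Pi$ such that $f(\Pi\cap U)$ lies in no circle. By Proposition 4.2 and Lemma 4.1, the restriction to $\Pi$ is smooth of rank $2$ near some point $z$. So $z$ is regular, with chords $l_1,l_2\subset\Pi$.

On each of these chords choose three points with distinct images. Through each of the six points choose a hyperplane $H_i$, transversal to the corresponding chord, such that $f(H_i\cap U)$ lies in no circle. A generic small perturbation of a hyperplane containing $\Pi$ will do, because having four independent lifts is an open condition. By induction, $f|_{H_i\cap U}$ is smooth outside a hyperplane of $H_i$.

Let $\pi_i$ be the projection to $H_i$ parallel to the corresponding chord. By (8), on a ball about $z$ the value $f(\xi)$ is a smooth function of $f(\pi_1\xi),\dots,f(\pi_6\xi)$. Thus $f$ is smooth on this ball outside finitely many hyperplanes. It is continuous and nonconstant on the ball, so it is nonconstant on some smaller ball avoiding those hyperplanes.

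By Lemma 4.1 and Proposition 3.1, there is now a ball $\Omega$ on which $f$ is quadratic or satisfies $(*)$. It remains to pass from $\Omega$ to $U$.

**Step 2: suppose that $(*)$ holds on $\Omega$.** Let $F$ be a continuous lift of $f$ on $U$, and let $\bar F$ be its class modulo $v$. The values of $L$ span at least three dimensions, since $f(\Omega)$ lies in no circle.

Let $z\in U$ with $L(z)\ne0$. Choose $x_1,x_2\in\Omega$ such that $L(z),L(x_1),L(x_2)$ are independent, and let $l_i$ be the chord through $z$ and $x_i$. The map $f$ is nonconstant on $l_i\cap\Omega$, so $F(z)$ lies in the span of $F(l_i\cap\Omega)$. Hence $\bar F(z)\in\operatorname{span}(L(z),L(x_i))$ for both $i$. Therefore
$$\bar F(z)\in\mathbb R\,L(z).\tag{9}$$

Next, $L$ has no zero $z\in U$. Otherwise, on each chord through $z$ not contained in $\{L=0\}$, (9) would allow at most two values of $f$ away from $z$. By continuity $f$ would be constant on these chords, and hence on $U$.

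*Case $\langle v,v\rangle\neq0$.* Normalize $\langle v,v\rangle=\varepsilon=\pm1$ and identify $E/\mathbb Rv$ with $v^\perp$. By (9), $f=[L+\beta v]$ with $\beta$ continuous and $\beta^2=-\varepsilon\langle L,L\rangle$.

If $\varepsilon=-1$, then $v^\perp$ is positive definite, so $\beta$ never vanishes. If $\varepsilon=1$ and $\beta(z)=0$, then $\langle L,L\rangle$ has the local maximum $0$ at $z$. The values of the linear part of $L$ are then orthogonal to the null vector $L(z)$ and have nonpositive square. So they are multiples of $L(z)$, which is impossible since $L$ spans at least three dimensions.

Thus $\beta$ has constant sign. Replacing $v$ by $-v$ if necessary, we get (R).

*Case $\langle v,v\rangle=0$.* Choose a chart with $[v]=\infty$ and write $L=(\ell,M)$. By (9), at each point either $f=\infty$, or $\ell\ne0$ and $f=M/\ell$. By continuity, a single alternative holds throughout each of the convex sets $U\cap\{\ell>0\}$ and $U\cap\{\ell<0\}$. So $f$ is projective or, after a possible change of sign of $L$, of type (T).

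**Step 3: suppose that $f=g=[Q]$ on $\Omega$.** If $g$ is projective, then $(*)$ holds on a smaller ball and Step 2 applies. Assume that $g$ is not projective.

The points $z\in U$ where $Q(z)\ne0$ and $g$ has rank at least $2$ are dense. Fix one. For a nonempty open set of chords $l$ through $z$, the map $g$ is nonconstant on $l\cap\Omega$. For these chords $f$ and $g$ have the same circle, which contains both $f(z)$ and $g(z)$. By Lemma 2.2, $f(z)=g(z)$.

Hence $f=[Q]$ wherever $Q\ne0$. If $Q(z)=0$ at some $z\in U$, then by Lemma 2.3 the map $[Q]$ is constant along rays from $z$. Continuity of $f$ at $z$ would then make $f$ constant. So $Q$ has no zero in $U$, and (Q) holds. ∎

## 6. Proof of Theorem 3

**(a)** If $\operatorname{rank}A\ge2$, use Lemma 2.1 and the model (4).

If $\operatorname{rank}A=1$, write $A=\ell e$ with $|e|=1$, and let $\perp$ denote the component orthogonal to $e$. The second identity in (2) gives
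$$\ell^2D^\perp=\big(|B|^2+2\ell\,(e,C)\big)B^\perp.$$
So $B^\perp$ vanishes on $\{\ell=0\}$, and $B^\perp=\ell B_1$ with $B_1$ linear. Use the model of $A+B^\perp$, with $p=0$ and $q=|B_1|^2$.

For the $C^3$ counterexample, work in $\mathbb R^3$. Put $B=x_3(x_2,-x_1,0)$ and $q=|B|^2/|x|^2$, and define
$$\Phi(x)=\frac{(1-q)x+B}{1-q+q^2},\qquad\Phi(0)=0.$$
The derivatives of order $k$ of $\Phi-x-B$ are $O(|x|^{4-k})$, so $\Phi$ is $C^3$. The inverted map $\Phi/|\Phi|^2=((1-q)x+B)/|x|^2$ takes vector lines to straight lines, so $\Phi$ takes them to circles.

A quadratic map with the same 1-jet and the same circles would have quadratic term $B+\lambda(x)x$ with $\lambda$ linear. By (3), $|x|^2$ would divide $|B|^2=x_3^2(x_1^2+x_2^2)$, which is false.

**(b)** Here $A(\alpha,x)=x$ and $B(0,x)=0$. By (3), also $B(\alpha,0)=0$. So $B=\Gamma_\alpha x$ is bilinear, and $p,q$ depend only on $\alpha$.

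By (3) again, $J_\alpha=\Gamma_\alpha-p(\alpha)$ is skew and $J_\alpha^2=-(q-p^2)(\alpha)$. Thus $V=\{J_\alpha:\alpha\in K\}$ is a Euclidean space with $J^2=-|J|^2$ for $J\in V$. Its inclusion in $\operatorname{End}\mathbb R^n$ extends to a representation $\phi$ of $\mathrm{Cliff}(V)$, as in [T2]. The model (4) is
$$\frac{(1-p+J_\alpha)x}{(1-p)^2+|J_\alpha|^2}=(1-p-J_\alpha)^{-1}x.$$
This is (1) with $\iota\alpha=p(\alpha)+J_\alpha$.

Dropping $p$ does not change the circles through $0$. Under the nondegeneracy assumption of [T2], the map $\alpha\mapsto J_\alpha$ is injective, and it gives the embedding in that paper.

**(c)** Apply Theorem 1 on a ball about $0$.

In type (R), the span of the lifts of each circle $\mathcal C(l)$ equals $\operatorname{span}(L(l),v)$, so it contains $v$. For the lines of $\mathbb R^n$ passing near $0$, these spans intersect only in the null line $\infty$. So type (R) is impossible.

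In type (T) we must have $\ell(0)>0$, since $\Phi$ is injective on $\mathbb R^n$. Hence $\Phi$ is quadratic near $0$ in all cases. By Lemma 2.2 it equals its model, which is (1). ∎

## 7. Proof of Theorem 2

A *normed pairing* of size $[r,s,n]$ is a bilinear map $\beta:\mathbb R^r\times\mathbb R^s\to\mathbb R^n$ with $|\beta(w,x)|=|w||x|$. The Hurwitz–Radon theorem says that a pairing of size $[r,N,N]$ exists if and only if $r\le\rho(N)$; see [Sh].

The linear fibres and "hidden" pairings in the next lemma come from the work of Lam [La] and Yiu [Yi]. The additional fact we need is surjectivity.

**Lemma 7.1.** *Let $g$ be a quadratic map from an open subset of $\mathbb{RP}^n$ to $S^n$ whose image has an interior point. Then $g$ extends to a smooth surjection $\mathbb{RP}^n\to S^n$. Each fibre is a projective subspace. If a fibre has dimension $k-1$, there is a surjective normed pairing of size $[k,n+1-k,n]$.*

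*Proof.* Take $Q=(Q_0,P,Q_\infty)$ homogeneous on $\mathbb R^{n+1}$. If $Q(z)=0$ for some $z\ne0$, then by Lemma 2.3 $Q$ is invariant under translations along $z$. So $g$ factors through $\mathbb{RP}^{n-1}$, contradicting Sard's theorem. Thus $g$ is defined everywhere.

Since $|P|^2=Q_0Q_\infty$, the form $Q_0+Q_\infty$ is definite. After a change of sign, $Q_0,Q_\infty\ge0$.

Move a given value of $g$ to $0$. Its fibre is the projectivization of $K=\ker Q_\infty$. In particular, a regular value in the image has exactly one preimage. So $g$ has degree $1$ modulo $2$ and is onto.

Let $K'$ be a complement of $K$. The forms $Q_0|_K$ and $Q_\infty|_{K'}$ are positive definite. Since $P|_K=0$, for $w\in K$ and $x\in K'$ we have $P(w+x)=\beta(w,x)+P(x)$ with $\beta$ bilinear. For $0\le t\le1$ put
$$Q^t(w+x)=\big(Q_0(w+tx),\ \beta(w,x)+tP(x),\ Q_\infty(x)\big).$$
This vector is null: divide the identity $|P|^2=Q_0Q_\infty$ at $w+tx$ by $t^2$, and use continuity at $t=0$. It is nonzero when $w+x\ne0$.

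At $t=0$ we see that $\beta$ is normed. The map $[Q^0]$ is homotopic to $g$, so it has degree $1$ modulo $2$ and is onto. In the chart it equals $\beta(w,x)/Q_0(w)$. Hence $\beta$ is onto. ∎

**Proposition 7.2.** *If there is a surjective normed pairing of size $[r,s,n]$ with $r,s\ge2$ and $r+s=n+1$, then $n$ is not rigid.*

*Proof.* Choose such a pairing $\beta$ with $r$ minimal. Apply Lemma 7.1 to its Hopf map $[(|w|^2,\beta(w,x),|x|^2)]$. For $y\in\mathbb R^n\setminus0$, the linear space underlying the fibre over $y$ projects isomorphically onto
$$W_y=\{0\}\cup\{w\ne0:\ y\in\beta(w,\mathbb R^s)\}\subset\mathbb R^r.$$
By the lemma and the minimality of $r$, the dimension of $W_y$ is $1$ or $r$. It is $r$ exactly when $y$ lies in the linear subspace
$$Z=\bigcap_{w\ne0}\beta(w,\mathbb R^s).$$
Put $N=\dim Z$.

The pairing induces a map $b:X=\mathbb{RP}^{r-1}\times\mathbb{RP}^{s-1}\to\mathbb{RP}^{n-1}$. Let $Y=b^{-1}(\mathbb PZ)$, which may be empty. The first projection and $b$ identify $Y$ with $\mathbb{RP}^{r-1}\times\mathbb PZ$, and $Y$ is a closed submanifold of $X$.

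Outside $Y$, the map $b$ is a bijection onto the complement of $\mathbb PZ$. It therefore induces a homeomorphism of the compact quotients $X/Y$ and $\mathbb{RP}^{n-1}/\mathbb PZ$. With $\mathbb F_2$ coefficients,
$$H^*(X,Y)\cong H^*(\mathbb{RP}^{n-1},\mathbb PZ).$$

The restriction $H^*(\mathbb{RP}^{n-1})\to H^*(\mathbb PZ)$ is onto. So is $H^*(X)\to H^*(Y)$, because the ring generators of $H^*(Y)$ extend to $X$ via the first projection and $b$. Comparing total dimensions gives
$$rs-rN=n-N.$$
Since $n=r+s-1$ and $r\ge2$, it follows that $N=s-1$.

Let $\pi$ be the projection onto $\mathbb R^n/Z$, a space of dimension $r\ge2$. The maps $\pi\circ\beta(w,\cdot)$ form a linear space, and they have rank one for $w\ne0$. A linear space of maps of rank at most one has a common image line or a common kernel hyperplane. The first case is excluded because $\beta$ is onto.

Restricting $\beta$ to the common kernel gives a normed pairing of size $[r,N,N]$, with values in $Z$. Hence $r\le\rho(N)$, and $n=N+r$. ∎

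**The rigid case.** Let $n$ be rigid, and let $g$ be a quadratic map with source $\mathbb R^n$ and rank $n$ somewhere. We claim that $g$ is projective.

The space $\mathbb{RP}^n$ is not homeomorphic to $S^n$, so some fibre in Lemma 7.1 has $k\ge2$. By Proposition 7.2, $k=n$, and the fibre is a hyperplane $\{\ell=0\}$. Move its image to $\infty$. Then $Q_0=\ell^2$ up to a factor, and $P=\ell M$. So $g=M/\ell$, as claimed. At a point of rank $n$ we have $\ell\ne0$, so $\infty$ is a second common point of the circles through its image.

Now let $n\ge3$, and let $g$ be quadratic with source $\mathbb R^m$ and rank $n$ at $0$. For each complement $W$ of $\ker d_0g$, the circles of the vector lines in $W$ have a second common point $y_W$. If $\dim(W\cap W')\ge2$, then $y_W=y_{W'}$, because distinct circles share at most two points.

Any two complements are joined by a chain in which consecutive members share at least $n-1\ge2$ dimensions: change the lift of one basis vector of $\mathbb R^m/\ker d_0g$ at a time. So $y_W$ does not depend on $W$, and $g$ is projective by Lemma 2.2.

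Statement 2 now follows from Theorem 1 and Sard's theorem, and statement 3 follows from Theorem 3(a). For $n\ge3$ this covers every source $\mathbb R^m$.

**The nonrigid case.** Let $n=N+r$ with $2\le r\le\rho(N)$, and take a normed pairing $\beta$ of size $[r,N,N]$. The map
$$g(w,x)=\frac{(w,\ \beta(w,x))}{|w|^2}$$
is a diffeomorphism of $(\mathbb R^r\setminus0)\times\mathbb R^N$. It is quadratic, with homogeneous lift $\big(|w|^2,\ (tw,\beta(w,x)),\ t^2+|x|^2\big)$.

Its fibre over $\infty$ in $\mathbb{RP}^n$ has dimension $N$, and $1\le N\le n-2$. The fibres of a projective map of rank $n$ are points and one hyperplane. So $g$ is not projective on any open set, and in particular it is not of type (T) on any ball.

By Lemma 2.2, the circles of the lines through any given point have no second common point. Thus statement 3 fails. For a map of type (R), the circles of the lines through $z$ all contain the second point $\big[L(z)-\sqrt{-\varepsilon\langle L(z),L(z)\rangle}\,v\big]$. So $g$ is not classical on any ball, and statement 2 fails too. ∎

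**The list of rigid dimensions.** Let $\nu$ be the 2-adic valuation. Suppose that $n=N+r$ with $2\le r\le\rho(N)$. Since $\rho(N)\le2^{\nu(N)}$, the number $n-1$ is not a power of $2$, and $\nu(n-1)=\nu(r-1)$. If $16\mid n-1$, this forces $r\ge17$, hence $N\ge256$ and $n\ge273$. The value $273=256+17$ does occur.

Conversely, suppose that $n-1$ is not a power of $2$ and that $j=\nu(n-1)\le3$. Then $r=2^j+1$ and $N=n-r$ satisfy $r\le\rho(2^{j+1})\le\rho(N)$, so $n$ is not rigid. This gives the list stated after Theorem 2.
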